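\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\sm}{\wedge}
\newcommand{\lra}{\longrightarrow}
\newcommand{\step}{\rightsquigarrow}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\infl}{\mathrm{inf}\,}
\newcommand{\coind}{\mathrm{coind}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tE}{\widetilde{E}}

\begin{document}
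\title{The periodicity theorem for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an equivariant periodicity theorem for every compact Lie group $G$. Let $X$ be a rationally trivial finite $p$-local $G$-spectrum, $V$ a virtual complex representation and $U$ a set of closed subgroups. We give a necessary and sufficient condition for $X$ to have a self-map, in some degree $jV$, whose geometric fixed points are periodic at the subgroups in $U$ and nilpotent at all others. For finite groups, the existence of such maps is a recent theorem of Burklund, Hausmann, Levy and Meier. In positive dimension exactly two new constraints appear, one from the topology on the space of subgroups and one from cotoral inclusions. The proof uses (i) descent from complex cobordism, (ii) a finite isotropy separation, and (iii) division of the $p$-series by Euler classes.
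\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
There are two basic structural problems about finite $G$-spectra: to classify the objects up to thick tensor ideals, and to classify their central self-maps up to iteration. For the trivial group they are solved by the thick subcategory and periodicity theorems of Hopkins and Smith \cite{HS}.

Greenlees \cite{G} solved the first problem rationally for every compact Lie group. His answer involves two structures on the set of closed subgroups: a topology, and the order of cotoral inclusion, which is forced by the Localization Theorem. In positive chromatic height the first problem was taken up in \cite{BS, BHN, BGH}.

The second problem was studied by Behrens and Carlisle \cite{BC}, and a periodicity theorem for finite groups was recently proved by Burklund, Hausmann, Levy and Meier \cite{BHLM}. Here we prove one for all compact Lie groups, in all positive heights. The two structures of \cite{G} account for everything that is new in positive dimension.

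\subsection{Periodic maps}
Fix a prime $p$ and localize at $p$ throughout. The {\em type} of a finite spectrum $F$ is the least $n$ with $K(n)_*F\neq 0$, and is $\infty$ if $F\simeq 0$. Suppose $F$ has type $n$, with $1\leq n<\infty$. We call $g:\Sigma^dF\to F$ {\em periodic} in either of two cases:
\begin{itemize}
\item $d=0$ and $g$ is an equivalence;
\item $d>0$ and $g$ is a $v_n$-self map, meaning that $K(m)_*g$ is invertible for $m=n$ and nilpotent for $m>n$.
\end{itemize}

Let $X$ be a finite (that is, compact) $G$-spectrum, and let $c(H)$ be the type of its geometric fixed point spectrum $\Phi^HX$. We assume throughout that $X$ is rationally trivial, or equivalently that $c(H)\geq 1$ for all $H$.

\begin{defn}
Let $V$ be a virtual complex representation of $G$, and let $U$ be a conjugation invariant set of closed subgroups on which $c$ is finite. A map $f:S^V\sm X\to X$ {\em has locus $U$} if $\Phi^Hf$ is periodic for $H\in U$ and nilpotent for $H\notin U$.
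\end{defn}

\subsection{Steps and their orders}
A {\em point} of $X$ is a pair $(H,n)$ with $c(H)\leq n<\infty$. Given a point $(H,n)$ and a closed normal subgroup $K$ of $H$, we say there is a {\em step}
$$
\begin{array}{ll}
(H,n)\step (K,n)&\mbox{if $H/K$ is a circle,}\\
(H,n)\step (K,n+1)&\mbox{if $H/K$ is a non-trivial cyclic $p$-group.}
\end{array}
$$
The target of a step is again a point of $X$. This is the chromatic Smith theorem of \cite{BHN, BGH}.

Write $V^K=V^H+\sum_{\psi}m_\psi\psi$, where $\psi$ runs through the non-trivial characters of $H/K$. The {\em order} of the step is
$$
\ell=\begin{cases}
\displaystyle -\sum_{\psi}m_\psi\,|\ker\psi|_p^{\,n}&\mbox{if $H/K$ is a circle,}\\[3ex]
\displaystyle \Bigl(1-\frac1p\Bigr)|H/K|^{n+1}\,\frac{\dim V^H}{2p^n-2}-\sum_{\psi}m_\psi\,|\ker\psi|^{n+1}&\mbox{if $H/K$ is cyclic.}
\end{cases}
$$
Here kernels are taken in $H/K$, the symbol $|\cdot|_p$ denotes the $p$-part of the order, and dimensions are real. We will see that $\ell$ is the order of vanishing of a quotient of Euler classes.

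\begin{defn}\label{defn:adm}
A point $(H,n)$ is {\em live} if $H\in U$ and either $n=c(H)$ or $\dim V^H=0$. The pair $(V,U)$ is {\em admissible} for $X$ if the following hold.
\begin{enumerate}
\item The set $U$ is open and closed in the Hausdorff metric, and $\dim V^H\geq 0$ for $H\in U$.
\item Every step with live source has order $\ell\geq 0$.
\item The target of a step is live if and only if its source is live and $\ell=0$.
\end{enumerate}
\end{defn}

These conditions are unchanged if $V$ is replaced by a positive multiple.

\subsection{The periodicity theorem}
\begin{thm}\label{thm:main}
Let $G$ be a compact Lie group and $X$ a rationally trivial finite $p$-local $G$-spectrum. There is a map
$$f:S^{jV}\sm X\lra X$$
with locus $U$, for some $j\geq 1$, if and only if $(V,U)$ is admissible for $X$.

Any two such maps have a common iterate. If $X'$ has the same type function as $X$ and $f'$ is such a map for $X'$, then suitable iterates of $f$ and $f'$ commute with all maps $X\to X'$.
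\end{thm}

Periodic maps are always available.

\begin{cor}\label{cor:exist}
Suppose the point $(H,c(H))$ of $X$ is not the target of a step. Then $X$ has a self-map which is a $v_{c(H)}$-self map at all subgroups in some neighbourhood of the conjugacy class of $H$, and is nilpotent at all other subgroups. If $X\not\simeq 0$ then such a point exists.
\end{cor}

The theorem also accounts for all self-maps which are central in the tensor sense.

\begin{cor}\label{cor:central}
A map $f:S^V\sm X\to X$ has a locus if and only if $f^j\sm 1=1\sm f^j$ as self-maps of $X\sm X$ for some $j\geq 1$.
\end{cor}

The circle steps cannot be replaced by conditions on finite subgroups (Example \ref{ex:no}). We do not treat spectra with non-trivial rationalization.

\subsection{Earlier work}
For finite $G$, the existence statement is due to \cite[Theorem 1.10]{BHLM}, where type $0$ is also allowed. For $n=c(H)$, the order of a cyclic step is their number $l_H(K)$. The plan of descending from complex cobordism and reducing to abelian subquotients is theirs too. Their argument uses forthcoming results of Burklund, notably that $S^0\to MU$ is pro-descendable. Theorem \ref{thm:descent} plays the role of those results here. We claim no priority for it, but give a complete proof based on the filtration of Devinatz, Hopkins and Smith \cite{DHS}.

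Lemma \ref{lem:unique} is an argument of Hopkins and Smith \cite{HS}. The use of flag manifolds in Proposition \ref{prop:flag} goes back to Quillen; see \cite{MNN}. The classes $b_\chi$ of Section \ref{sec:ab} are Borel analogues of the equivariant $v_n$-classes of Hausmann and Meier \cite{HM}.

\subsection{Notation and quoted results}
Subgroups are closed, and $\sub(G)$ is the compact space of subgroups in the Hausdorff metric. A {\em ring} is an $E_1$-ring in spectra or $G$-spectra. Non-equivariant spectra are regarded as $G$-spectra by inflation, and $\End(X)=F(X,X)$. We use \cite{LMS} for standard facts about change of groups.

The coefficient of $T^{p^n}$ in the $p$-series $[p](T)$ is $v_n\in MU_*$, and $I_n=(p,v_1,\ldots,v_{n-1})$. The ideal $I_n$, and the class of $v_n$ modulo $I_n$, are invariant under strict isomorphisms. We write $h$ for the $MU$-Hurewicz map. We use the following results.
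\begin{itemize}
\item[(N1)] For a homotopy ring spectrum $R$, an element of $\pi_*R$ with nilpotent image in $MU_*R$ is nilpotent \cite[Theorem 1]{DHS}.
\item[(N2)] The same holds if its image in $K(m)_*R$ is nilpotent for all $0\leq m\leq\infty$ \cite[Theorem 3]{HS}.
\item[(N3)] Let $F$ be finite of type $n\geq 1$. A $v_n$-self map of $F$ has an iterate whose image in $K(n)_*\End(F)$ is a power of $v_n$. The centre of $\pi_*\End(F)$ maps to $\F_p[v_n]$ with nil kernel, and contains a $v_n$-self map \cite[Section 3 and Theorem 11]{HS}.
\end{itemize}

\part{Descent}

\section{Patterns and their realizations}
In this section we describe periodic maps as elements of ring spectra, and show that they can be glued without checking any compatibility.

Fix $V$. Since $V$ is complex, the symmetry of $S^V\sm S^V$ is homotopic to the identity, so no signs occur in the graded rings $\bigoplus_j\pi^G_{jV}B$. The complex orientation identifies $\Phi^HS^V$ with $S^{\dim V^H}$.

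\begin{defn}
A {\em pattern} $x$ is a conjugation invariant family of elements $x_H\in MU_{\dim V^H}$. Let $B$ be a ring $G$-spectrum in which $p$ is nilpotent. A {\em realization} of $x$ in $B$ is an element $y\in\pi^G_{jV}B$, with $j\geq 1$, such that
$$h(\Phi^Hy)-x_H^j\in MU_*\Phi^HB$$
is nilpotent for every $H$. If there is one, we say that $B$ {\em realizes} $x$.
\end{defn}

Since $x_H$ is central, powers of realizations are realizations. So are their images under ring maps.

\begin{lemma}\label{lem:unique}
A realization has a power which is central in $\bigoplus_j\pi^G_{jV}B$. Two realizations $y,y'$ with the same $j$ satisfy $y^{p^m}=(y')^{p^m}$ for large $m$.
\end{lemma}

\begin{proof}
Suppose $z\in \pi^G_{jV}B$ and $h(\Phi^Hz)$ is nilpotent for all $H$. By (N1) the telescope of $z$ has trivial geometric fixed points, so it is contractible. Since $S^0$ is compact, $z$ is nilpotent.

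It follows that commuting realizations with the same $j$ have nilpotent difference. As $p$ is nilpotent, their $p^m$-th powers agree for large $m$. Apply this to $y\sm 1$ and $1\sm y$ in $B\sm B^{op}$. Letting that ring act on $B$ shows that $y^{p^m}$ is central. It therefore commutes with $(y')^{p^m}$, and we apply the observation again.
\end{proof}

\begin{lemma}\label{lem:pullback}
If $B=B_1\times_{B_0}B_2$ is a pullback of rings, and $B_1$ and $B_2$ realize $x$, then so does $B$.
\end{lemma}

\begin{proof}
For any pullback of rings, the kernel of $\pi_*B\to\pi_*B_1\times\pi_*B_2$ has square zero. Indeed, it is the image of the $\pi_*B$-linear boundary map from $\pi_{*+1}B_0$, and it acts as zero on $\pi_{*}B_0$. In particular $p$ is nilpotent in $B$.

By Lemma \ref{lem:unique} we may choose realizations in $B_1$ and $B_2$ with the same image in $B_0$. They come from an element of $\pi^G_{jV}B$. The first remark, applied to $MU\sm\Phi^HB$, shows that this element is a realization.
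\end{proof}

\begin{lemma}\label{lem:coind}
If $N\subseteq G$ and the ring $N$-spectrum $B$ realizes the restriction of $x$, then $\coind_N^GB$ realizes $x$.
\end{lemma}

\begin{proof}
Let $y\in\pi^N_{jV}B=\pi^G_{jV}\coind_N^GB$ be a realization for $N$, and fix $L\subseteq G$. For an $L$-space $Y$ over $G/N$, form the $(L\times N)$-space $\widetilde Y=Y\times_{G/N}G$ and the ring $L$-spectrum
$$B(Y)=F(\widetilde Y_+,\infl B)^N.$$
This functor takes homotopy colimits to limits, and $B(G/N)$ is the restriction of $\coind_N^GB$. For an orbit $L/L'$ with base point over $gN$, the ring $B(L/L')$ is coinduced from the $L'$-spectrum obtained from $B$ by conjugation and restriction.

Consider the image of $h(\Phi^Ly)-x_L^j$ in $MU_*\Phi^LB(Y)$. If $Y=L/L'$ with $L'\neq L$, this ring is zero. If $Y$ is a point over $gN$, the element is nilpotent by the hypothesis at $g^{-1}Lg\subseteq N$. Now $G/N$ is a finite $L$-CW-complex \cite{Illman}, and attaching a cell gives a pullback of rings. By the square zero property above and induction on cells, the element is nilpotent for $Y=G/N$.
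\end{proof}

For a ring $R$, let $i_R:I_R\to S^0$ be the fibre of the unit. An object $Y$ is {\em $R$-nilpotent} if $i_R^{\sm s}\sm Y$ is null for some $s$. These objects form a thick tensor ideal containing all $R$-modules.

\begin{lemma}\label{lem:nil}
Suppose that $p$ is nilpotent in $B$ and that $B$ is $R$-nilpotent. If $B\sm R$ realizes $x$, then so does $B$.
\end{lemma}

\begin{proof}
Define rings by $T_1=R$ and $T_{s+1}=T_s\times_{T_s\sm R}R$. The fibre of $S^0\to T_s$ is $I_R^{\sm s}$, and the projection $T_{s+1}\to T_s$ induces $1\sm i_R$ on fibres. By Lemma \ref{lem:pullback}, every $B\sm T_s$ realizes $x$.

Choose $s$ with $i_R^{\sm s}\sm B$ null. Then $B\sm I_R^{\sm 2s}\to B\sm I_R^{\sm s}$ is null. Hence the image in $B\sm T_s$ of a realization in $B\sm T_{2s}$ comes from $B$. Its preimage is a realization because $B\to B\sm T_s$ is split injective.
\end{proof}

\begin{lemma}\label{lem:colim}
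Let $R^1\to R^2\to\cdots$ be non-equivariant rings with colimit $R^\infty$, such that each $MU\sm R^i\to MU\sm R^{i+1}$ is split injective. If $p$ is nilpotent in $B$ and $B\sm R^\infty$ realizes $x$, then so does some $B\sm R^i$.
\end{lemma}

\begin{proof}
By compactness a realization comes from some $B\sm R^i$. The map $MU_*\Phi^H(B\sm R^i)\to MU_*\Phi^H(B\sm R^\infty)$ is injective for every $H$.
\end{proof}

\section{Descent from complex cobordism}
Our aim here is to show that it is enough to realize a pattern after smashing with $MU$.

\begin{thm}\label{thm:descent}
If $p$ is nilpotent in $B$ and $B\sm MU$ realizes $x$, then $B$ realizes $x$.
\end{thm}

Let $X(r)$ be the Thom spectrum of the double loop map $\Omega SU(r)\to\Omega SU\simeq BU$. These are $E_2$-rings with $X(1)=S^0$ and colimit $MU$. For $E=H\Z_{(p)}$ or $MU$, we have $E_*X(r)=E_*[\beta_1,\ldots,\beta_{r-1}]$ with $|\beta_i|=2i$ \cite{DHS}.

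Fix $r$ and put $P=X(r)$ and $Q=X(r+1)$. Then $\pi_*(Q\sm_PH\Z_{(p)})=\Z_{(p)}[\beta_r]$, so as a right $P$-module $Q$ has one cell in each dimension $2ri$. Let $Z_k$ consist of the cells with $i<p^k$, and let $R_k=\Hom_P(Z_k,Z_k)$.

\begin{lemma}\label{lem:Rk}
(i) For each finite skeleton $J$ of $I_Q$, the composite $J\sm J\to S^0\to R_k$ is null for large $k$.

(ii) The spectrum $P$ is $R_k$-nilpotent.

(iii) The unit $MU\to MU\sm R_k$ is split injective.
\end{lemma}

\begin{proof}
(i) We work in right $P$-modules and put $D=2rp^k$. The projection $\Omega SU(r+1)\to\Omega S^{2r+1}$ is invariant under right multiplication by $\Omega SU(r)$. The Thom diagonal and the stable James splitting therefore give a $P$-module map
$$Q\lra\Omega S^{2r+1}_+\sm Q\lra\Sigma^DQ .$$
In homology the first map is a ring map taking $\beta_r$ to $\iota\otimes 1+1\otimes\beta_r$, where $\iota$ is the polynomial generator of $H_*\Omega S^{2r+1}$. The composite thus takes $\beta_r^{p^k+i}$ to $\binom{p^k+i}{i}\beta_r^i$, and the coefficient is a unit for $i<p^k$. It is null on $Z_k$ for dimensional reasons. We obtain a map
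$$\delta:Q/Z_k\lra\Sigma^DQ$$
whose fibre has no homotopy below degree $2D-1$.

Let $J$ have dimension $d$, and write $v:J\to S^0$ for the restriction of $i_Q$. Since $v\sm Q$ is null, there is a map $\phi:\Sigma J\sm Z_k\to Q/Z_k$ with $\partial\phi=\Sigma v\sm Z_k$, where $\partial:Q/Z_k\to\Sigma Z_k$ is the boundary. By naturality, the suspension of $v\sm v\sm Z_k$ is $\partial\psi$, where
$$\psi=(v\sm Q/Z_k)\circ(J\sm\phi).$$
The map $\delta\psi$ factors through $v\sm\Sigma^DQ$, so it is null. The source of $\psi$ has cells of dimension at most $2d+D-1$. If $D>2d$, it follows that $\psi$ is null. Hence $v\sm v\sm Z_k$ is null as a $P$-module map, which is the adjoint of the assertion.

(ii) Since $P$ is an $E_2$-ring, its modules form a monoidal category. Let $u:M\to P$ be the fibre of the bottom cell $P\to Z_k$. Regard $u$ as an element of the ring spectrum
$$\bigvee_{s\geq0}\Hom_P(M^{\sm_Ps},P).$$
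As $M$ is compact, $h(u)$ is the composite $M\to P\to MU\sm P$. This is null, because $P\to MU\sm P$ extends over $Z_k$: the cells of $Z_k$ and the homotopy of $MU\sm P$ are in even degrees. By (N1), $u^{\sm_Ps}$ is null for some $s$. Thus $P$ is a retract of its cofibre, which is finitely built from the $R_k$-modules $Z_k\sm_PM^{\sm_Pi}$.

(iii) Evaluation on the bottom cell gives a unital map of spectra $R_k\to Z_k\to Q\to MU$. Smash with $MU$ and multiply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
By Lemma \ref{lem:colim}, some $B\sm X(r)$ realizes $x$. It therefore suffices to show that if $B\sm Q$ realizes $x$ then so does $B\sm P$.

Let $R^k=R_1\sm\cdots\sm R_k$, with colimit $R^\infty$. We claim that $R^\infty$ is $Q$-nilpotent. In $R^\infty$-modules, consider
$$I_Q^{\sm4}\sm R^\infty\lra I_Q^{\sm2}\sm R^\infty\lra R^\infty .$$
By Lemma \ref{lem:Rk}(i), each of these maps vanishes on every compact module mapping to its source. The first source is a sequential colimit of compact modules, so the telescope cofibre sequence shows that the first map factors through a sum of compact modules. The composite is therefore null, as claimed.

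By Lemma \ref{lem:nil}, $B\sm R^\infty$ realizes $x$. By Lemmas \ref{lem:colim} and \ref{lem:Rk}(iii), so does some $B\sm R^k$, and hence so does $B\sm P\sm R_1\sm\cdots\sm R_k$. Lemmas \ref{lem:nil} and \ref{lem:Rk}(ii) now let us remove the factors $R_i$ one at a time.
\end{proof}

\section{Isotropy separation}
A compact Lie group may have infinitely many conjugacy classes of subgroups, whereas Lemma \ref{lem:pullback} can only be used finitely often. We therefore remove a whole neighbourhood of a subgroup at each stage.

\subsection{Neighbourhoods of a subgroup}
For a complex representation $W$, let $a_W:S^0\to S^W$ be the inclusion, and let $S^{\infty W}=S^0[a_W^{-1}]$.

\begin{lemma}\label{lem:near}
Let $H$ be a normal subgroup of a compact Lie group $N$. Suppose given a finite $N$-spectrum $Y$, a locally constant function $\alpha$ on $\sub(N)$, and a compact smooth $H$-manifold $M$. Every sufficiently large complex representation $W$ of $N$ with $W^H=0$ has the following properties.

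(i) There is an equivalence $S^{\infty W}\sm Y\simeq S^{\infty W}\sm\infl\Phi^HY$, where $\Phi^HY$ is regarded as an $N/H$-spectrum. It may be chosen to identify a given self-map $f$ of degree $V$ with the inflation of $\Phi^Hf$.

(ii) If $W^L=0$ then $\alpha(L)=\alpha(LH)$.

(iii) If $K\subseteq H$ and $W^K=0$ then $M^K=M^H$.
\end{lemma}

\begin{proof}
If $L\not\supseteq H$, then the Peter--Weyl theorem for $N/L$ gives an irreducible $W$ with $W^L\neq0$ on which $H$ acts non-trivially. Since $H$ is normal, $W^H=0$. This proves (iii), as $M$ has finitely many orbit types.

It also shows that the sets $\{L\mid W^L=0,\ \alpha(L)\neq\alpha(LH)\}$ have empty intersection. They are closed and decrease with $W$, so (ii) follows by compactness.

Finally, the colimit of the $S^{\infty W}$ is the idempotent ring supported on the subgroups containing $H$. Its modules are identified with $N/H$-spectra by $\Phi^H$, so (i) holds in the colimit. Since the spectra involved are compact, the equivalence, its inverse and the required homotopies exist at a finite stage.
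\end{proof}

By the Montgomery--Zippin theorem \cite{MZ}, a subgroup of $G$ close to $H$ is conjugate to a subgroup of $H$ close to $H$. Taking $N=H$ in (i) gives the following.

\begin{cor}\label{cor:lc}
The homotopy types of $\Phi^HX$, and of $\Phi^Hf$ for a self-map $f$, are locally constant functions of $H$. In particular $c$ is locally constant, and every locus is open and closed. \qed
\end{cor}

\subsection{The pattern of a locus}
Suppose $(V,U)$ satisfies Definition \ref{defn:adm}(1). The functions $c(H)$ and $\dim V^H$ take finitely many values. After replacing $V$ by a multiple we may therefore define a locally constant pattern by
\begin{equation}\label{eq:x}
x_H=\begin{cases}\mbox{the power of $v_{c(H)}$ of degree $\dim V^H$}&\mbox{if } H\in U,\\ 0&\mbox{if } H\notin U.\end{cases}
\end{equation}
A point $(H,n)$ is live exactly when $x_H\notin I_n$. From now on $x$ denotes this pattern. Note that $p$ is nilpotent in $\End(X)$, since $X$ is compact and rationally trivial.

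\begin{lemma}\label{lem:dict}
A realization of $x$ in $\End(X)$ has locus $U$. Conversely, a map $S^{jV}\sm X\to X$ with locus $U$ has an iterate which realizes $x$. Furthermore, $I_{c(H)}$ acts nilpotently on $MU_*\End(\Phi^HX)$ whenever $c(H)<\infty$.
\end{lemma}

\begin{proof}
Let $F$ have type $n\geq1$ and let $g$ be a self-map. By (N1), $g$ is nilpotent if and only if $h(g)$ is. Suppose $h(g)-v_n^k$ is nilpotent. If $k=0$ then $g$ is an equivalence by (N1). If $k>0$ then the ring maps $MU\to K(m)$ show that $g$ is a $v_n$-self map.

Conversely, a self-equivalence of $F$ has finite order, since $[F,F]$ is finite. If $g$ is a $v_n$-self map, replace it by an iterate with image $v_n^k$ in $K(n)_*\End(F)$. The two images of $v_n$ in $K(n)_*MU$ agree, and $v_n=0$ in $K(m)_*MU$ for $m>n$. Applying (N2) to $MU\sm\End(F)$ shows that $h(g)-v_n^k$ is nilpotent. By Corollary \ref{cor:lc} and compactness, a single iterate serves for all subgroups.

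The same use of (N2) shows that each generator of $I_n$ is nilpotent in $MU_*\End(F)$.
\end{proof}

If $K$ is normal in $H$, the data $X,V,U$ induce data for $H/K$, namely $\Phi^KX$, $V^K$ and $\{L/K\mid K\subseteq L\subseteq H,\ L\in U\}$. The associated pattern is $L/K\mapsto x_L$, and admissibility is inherited.

\subsection{Reduction to Borel cohomology}
For a compact Lie group $\Gamma$, put $b_\Gamma=F(E\Gamma_+,MU)$.

\begin{prop}\label{prop:borel}
Suppose that for every $H\subseteq G$, with $\Gamma=N_G(H)/H$, the ring $b_\Gamma\sm\End(\Phi^HX)$ realizes the induced pattern. Then $B=MU\sm\End(X)$ realizes $x$.
\end{prop}

\begin{proof}
We show that $F(E\cF_+,B)$ realizes $x$ whenever $\cF$ is the family of subconjugates of finitely many subgroups. The family generated by $G$ gives the result, and the empty family gives the zero ring. The inductive step replaces one generator by finitely many of its proper subgroups. This process terminates by K\"onig's lemma, since descending chains of subgroups are finite.

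Let $H,H_1,\ldots,H_t$ generate $\cF$, with $H$ not subconjugate to any $H_i$. Put $N=N_G(H)$ and $\Gamma=N/H$. Choose $W$ as in Lemma \ref{lem:near} for the spectrum $X$, the function $x$ and the manifold $G/H\sqcup\coprod_iG/H_i$. Writing $V=V_+-V_-$, we also arrange that $W$ contains $V_+/V_+^H$ and $V_-/V_-^H$.

Let $\cF'$ be generated by the $H_i$ and the isotropy groups of $H$ on the sphere $S(W)$. Suppose $K\subseteq H$ and $W^K=0$. By Lemma \ref{lem:near}(iii), $K$ is not subconjugate to any $H_i$, and
\begin{equation}\label{eq:fusion}
g^{-1}Kg\subseteq H\quad\mbox{implies}\quad g\in N .
\end{equation}
Since $W$ is a representation of $N$, it follows that $\cF\setminus\cF'$ consists exactly of the conjugates of such $K$.

Applying $F(E\cF_+,-)$ to the Tate square for $\cF'$ expresses $F(E\cF_+,B)$ as a pullback of the rings
$$F(E\cF'_+,B)\qquad\mbox{and}\qquad B'=F(E\cF_+,\tE\cF'\sm B).$$
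By induction and Lemma \ref{lem:pullback}, it remains to show that $B'$ realizes $x$.

By (\ref{eq:fusion}), the map $G\times_NE\Gamma\to E\cF$ is an equivalence on $K$-fixed points for all $K\notin\cF'$. Hence
$$B'\simeq\coind_N^GF(E\Gamma_+,\tE\cF'\sm B).$$
The functor $F(E\Gamma_+,-)$ on $N$-spectra inverts $H$-equivalences. The maps $\tE\cF'\to\tE\cF'\sm S^{\infty W}\leftarrow S^{\infty W}$ and $MU\to\infl b_\Gamma$ are $H$-equivalences. With Lemma \ref{lem:near}(i), this gives an equivalence of rings
$$B'\simeq\coind_N^GF(E\Gamma_+,B''),\qquad B''=S^{\infty W}\sm\infl\bigl(b_\Gamma\sm\End(\Phi^HX)\bigr).$$
By Lemma \ref{lem:coind}, it is enough to realize the restriction of $x$ in $B''$.

Inflate a realization $y$ for $\Gamma$. Since $S^V$ and $S^{V^H}$ are identified once $a_W$ is inverted, we obtain an element of $\pi^N_{jV}B''$. If $W^L\neq0$ then $\Phi^LB''\simeq0$ and there is nothing to check. If $W^L=0$, the geometric $L$-fixed points of our element are $\Phi^{LH/H}y$, and $x_L=x_{LH}$ by the choice of $W$.
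\end{proof}

\begin{prop}\label{prop:flag}
Let $Y$ be a rationally trivial finite $\Gamma$-spectrum. If $b_A\sm\End(Y)$ realizes the restriction of a pattern for every abelian $A\subseteq\Gamma$, then $b_\Gamma\sm\End(Y)$ realizes the pattern.
\end{prop}

\begin{proof}
Let $M$ be the flag manifold of a faithful complex representation, and let $R=F(M_+,S^0)$. Since $M$ is a finite $\Gamma$-complex with abelian isotropy, Lemmas \ref{lem:pullback} and \ref{lem:coind} show that $b_\Gamma\sm\End(Y)\sm R$ realizes the pattern. By the projective bundle theorem, $b_\Gamma\sm R$ is a free $b_\Gamma$-module on a basis containing $1$. Thus $b_\Gamma$ is $R$-nilpotent, and Lemma \ref{lem:nil} applies.
\end{proof}

\part{Euler classes}

\section{The Localization Theorem}\label{sec:loc}
We now interpret the order of a step as a valuation and prove that admissibility is necessary.

Let $A$ be an abelian compact Lie group and write $V=\sum m_\chi\chi$. In a complex oriented Borel theory, each character $\chi$ has an invertible Thom class $u_\chi$ of degree $\chi-2$, and an Euler class $e_\chi=a_\chi u_\chi$. The element $\Phi^Lu_\chi$ is $1$ if $\chi$ is trivial on $L$, and is $e_\chi$ otherwise. Any element of degree $jV$ can be written $y=s\prod u_\chi^{jm_\chi}$ with $s$ of integer degree $j\dim V$, and then
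\begin{equation}\label{eq:loc}
\Phi^Ly=s\prod_{\chi|_L\neq1}e_\chi^{\,jm_\chi}.
\end{equation}

Consider a step $(H,n)\step(K,n')$ and put $C=H/K$. Let $E$ be a Lubin--Tate theory of height $n'$ with residue field $\F_p$. The ring $\cA=E^0(BC)$ is complete, Noetherian, local and flat over $E_0$. We use an orientation and a periodicity element to regard even classes in $MU^*(BC)$ as elements of $\cA$.

\begin{lemma}\label{lem:dvr}
There is a discrete valuation ring $\cV$, and a local map $\cA\to\cV$ whose kernel meets $E_0$ in $I_n$, with the following property. For a suitable normalization $\nu$ of the valuation, and all non-trivial characters $\psi$ of $C$,
$$
\begin{array}{lll}
\nu(v_n)=0,&\nu(e_\psi)=|\ker\psi|_p^{\,n}&\mbox{if $C$ is a circle,}\\[1ex]
\nu(v_n)=(1-1/p)|C|^{n+1},&\nu(e_\psi)=|\ker\psi|^{n+1}&\mbox{if $C$ is cyclic.}
\end{array}
$$
Consequently, if $v_n^k$ has degree $\dim V^H$, then $\nu(v_n^k\prod_\psi e_\psi^{-m_\psi})$ is the order of the step.
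\end{lemma}

\begin{proof}
For the circle take $\cV=\cA/I_n=\F_p[[t]]$. Since the formal group has height $n$, the series $[up^i](t)$ has order $p^{ni}$ when $u$ is prime to $p$.

For $C$ of order $p^j$, we have $E_0/I_n=\F_p[[v_n]]$. Over this ring $[p](T)$ begins with $v_nT^{p^n}$, its coefficients below $T^{p^{n+1}}$ are divisible by $v_n$, and the coefficient of $T^{p^{n+1}}$ is a unit. Its Newton polygon shows that points of order $p$ exist over the algebraic closure, and have valuation $\nu(v_n)/(p^{n+1}-p^n)$. Likewise, if $0<\nu(t)<\nu(v_n)$, the solutions of $[p](T)=t$ have valuation $\nu(t)/p^{n+1}$.

Let $\cV$ be the valuation ring of a finite extension containing a point $t$ of exact order $p^j$. This point defines the map from $\cA$. Normalizing by $\nu(t)=1$ gives the stated values.
\end{proof}

\begin{prop}\label{prop:nec}
If $\End(X)$ realizes $x$, then $(V,U)$ is admissible.
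\end{prop}

\begin{proof}
Fix a step as above, and let $Y=\Phi^KX$, a finite $C$-spectrum. The algebra
$$M=\pi_0^C\bigl(F(EC_+,E)\sm\End(Y)\bigr)$$
is finite over $\cA$. A realization of degree $jV$ gives an element $s\in M$ as in (\ref{eq:loc}).

Let $\fq$ be the kernel of $\cA\to\cV$. It contains no $e_\psi$ with $\psi$ non-trivial, and inverting these classes computes geometric $C$-fixed points. By flatness,
$$M_\fq\cong\cA_\fq\otimes_{E_0}E_0\End(\Phi^HX).$$
This is non-zero, because $c(H)\leq n$ and $\fq$ lies over $I_n$. By (\ref{eq:loc}), the element $s-\sigma$ is nilpotent in $M_\fq$, where
$$\sigma=x_H^j\prod_\psi e_\psi^{-jm_\psi}.$$
The finite commutative $\cA$-algebra $\cA[s]\subseteq M$ therefore has a prime over $\fq$, and $s=\sigma$ in its residue field. It follows that the image of $\sigma$ in the fraction field of $\cV$ is integral. We obtain a map $\cA[s]\to\cV$ with $s\mapsto\sigma$.

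An element of $M$ is invertible if its restriction to the trivial subgroup is. The restriction of $s-x_K^j$ is nilpotent, so $1-a(s-x_K^j)$ is invertible in $M$ for all $a\in\cA[s]$. By finiteness it is invertible in $\cA[s]$. Thus $s-x_K^j$ lies in every maximal ideal of $\cA[s]$, and so $\sigma$ and $x_K^j$ have the same image in the residue field of $\cV$.

The formal group over that field has height $n'$. Hence $\sigma$ is a unit of $\cV$ if and only if $(K,n')$ is live. If $(H,n)$ is not live then $\sigma$ maps to $0$. If it is live then $j\ell=\nu(\sigma)\geq0$ by Lemma \ref{lem:dvr}. These are conditions (2) and (3).
\end{proof}

\section{Abelian groups}\label{sec:ab}
In this section we prove the remaining existence statement.

\begin{prop}\label{prop:ab}
If $A$ is an abelian compact Lie group and $(V,U)$ is admissible for the $A$-spectrum $X$, then $b_A\sm\End(X)$ realizes $x$.
\end{prop}

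\subsection{Primes of the coefficient ring}
We now write characters additively, and $H^\vee$ denotes the character group of $H$. Call an abelian group $H$ {\em $p$-toral} if $\pi_0H$ is a $p$-group, and let $d(H)$ be the $p$-rank of $\pi_0H$.

Let $\cO=\bigoplus_iMU^{2i}(BA)$. Homogeneous power series over $MU_*$ can be evaluated on Euler classes in $\cO$. The element $e_\chi-e_\psi$ is a unit multiple of $e_{\chi-\psi}$, and $e_{u\chi}$ is a unit multiple of $e_\chi$ for $u$ prime to $p$. Consequently, for each prime $\fq$ of $\cO$ there is a $p$-toral subgroup $H(\fq)$ such that
$$e_\chi\in\fq\quad\mbox{if and only if}\quad\chi\mbox{ is trivial on }H(\fq).$$
We write $\kappa(\fq)$ for the residue field.

Fix a $p$-toral subgroup $H$ and an integer $n\geq1$, and put
$$Z(H,n)=\{\fq\mid H(\fq)\subseteq H\mbox{ and }I_{n+d(H/H(\fq))}\subseteq\fq\}.$$
For $\chi\in H^\vee$, define $e_\chi$ using a chosen extension of $\chi$ to $A$. Its image in $\kappa(\fq)$ is independent of the choice when $H(\fq)\subseteq H$. For such a prime we write
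$$\Lambda=(H/H(\fq))^\vee\subseteq H^\vee,\qquad d=d(H/H(\fq)),\qquad
\hat e_\chi=\begin{cases}1&\chi\in\Lambda,\\ e_\chi&\chi\notin\Lambda.\end{cases}$$
Thus the $p$-torsion subgroup $\Lambda[p]$ has order $p^d$, and $\hat e_\chi\neq0$ in $\kappa(\fq)$. The symbol $\doteq$ means equality in $\kappa(\fq)$ up to a factor in $\F_p^\times$.

\begin{lemma}\label{lem:b}
The set $Z(H,n)$ is the zero set of a homogeneous ideal. There are homogeneous elements $b_\chi\in\cO$, for $\chi\in H^\vee$, such that at every $\fq\in Z(H,n)$,
$$b_\chi\doteq\theta_\chi\,\hat e_\chi\prod_{p\psi=\chi}\hat e_\psi^{\,-p^n},\qquad\mbox{where}\quad
\theta_\chi=\begin{cases}1&\chi\notin\Lambda,\\0&\chi\in\Lambda\setminus p\Lambda,\\v_{n+d}&\chi\in p\Lambda.\end{cases}$$
\end{lemma}

\begin{proof}
Let $g_m(T)$ be the series whose $i$-th coefficient is that of $T^{ip^m}$ in $[p](T)$. Then $[p](T)\equiv g_m(T^{p^m})$ modulo $I_m$. Since $I_m$ is finitely generated, such congruences persist when we substitute Euler classes.

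Put $\epsilon_\psi=e_\psi^{p^n}$ and $P_\chi(T)=\prod_{p\psi=\chi}(T-\epsilon_\psi)$, an empty product being $1$. Dividing by the linear factors in turn gives a homogeneous identity in $\cO[[T]]$,
$$g_n(T)-e_\chi=P_\chi(T)Q_\chi(T)+R_\chi(T),$$
where $R_\chi$ is a polynomial of degree less than that of $P_\chi$. It comes from a universal identity of power series in $T$ and the $\epsilon_\psi$, so we may substitute $\epsilon_\psi+T$ for $T$ in it.

Let $\fq\in Z(H,n)$. We claim that $R_\chi=0$ over $\kappa(\fq)$. Two roots $\epsilon_\psi,\epsilon_{\psi'}$ of $P_\chi$ agree in $\kappa(\fq)$ exactly when $\psi-\psi'\in\Lambda[p]$, so every root has multiplicity $p^d$. Also $g_n(\epsilon_\psi)\equiv e_\chi$ modulo $\fq$, and $g_n(T)\equiv g_{n+d}(T^{p^d})$ modulo $I_{n+d}$. Therefore $g_n(\epsilon_\psi+T)-e_\chi$ is divisible by $T^{p^d}$ in $\kappa(\fq)[[T]]$, and so is $R_\chi(\epsilon_\psi+T)$. Thus $P_\chi$ divides $R_\chi$, which proves the claim.

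Put $b_\chi=Q_\chi(0)$, and compare coefficients in $g_n-e_\chi=P_\chi Q_\chi$ over $\kappa(\fq)$. If $\chi\notin p\Lambda$ then no root of $P_\chi$ is zero, and the constant term gives the formula. If $\chi\in p\Lambda$ then exactly $p^d$ roots are zero, and the coefficient of $T^{p^d}$ gives the formula.

Finally, suppose $\fq$ contains $I_n$, the Euler classes of the characters trivial on $H$, and the coefficients of $R_0$. Then $T^{p^d}$ divides $g_n$ over $\kappa(\fq)$, so $I_{n+d}\subseteq\fq$. These elements therefore cut out $Z(H,n)$.
\end{proof}

\subsection{Extending a live point}
Suppose now that $(H,n)$ is live with $n=c(H)$, so that $x_H=v_n^k$. Write $V|_H=\sum m_\psi\psi$.

The group $H^\vee$ embeds in $H^\vee\otimes\Z_{(p)}$. Put two characters in the same {\em class} if they generate the same $\Z_{(p)}$-submodule. For a class $\fc$, let $\chi_\fc$ generate the intersection of that submodule with $H^\vee$. Then $\fc$ consists of the $u\chi_\fc$ with $u$ an integer prime to $p$.

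For $\fc\neq\{0\}$, let $\ell_\fc$ be the order of the step from $(H,n)$ to $\ker\chi_\fc$, and put $\ell_{\{0\}}=k$. These are integers, and they are non-negative by admissibility. Only finitely many are non-zero: there are finitely many torsion characters, and a non-torsion character with $\ell_\fc\neq0$ has a non-zero multiple occurring in $V|_H$.

For a $p$-toral subgroup $K\subseteq H$, the group $\Lambda=(H/K)^\vee$ is a union of classes, and so is $p\Lambda$. Define
$$\Theta_K=\begin{cases}0&\mbox{if $\ell_\fc>0$ for some }\fc\subseteq\Lambda\setminus p\Lambda,\\
v_{n+d(H/K)}^{\,e}\ \mbox{ with }e=\sum_{\fc\subseteq p\Lambda}\ell_\fc&\mbox{otherwise.}\end{cases}$$
This depends only on $n$, $H/K$ and $V^K$. Note that $\Theta_H=x_H$.

\begin{lemma}\label{lem:s}
There is an element $s\in\cO$ of homotopy degree $\dim V$ such that at every $\fq\in Z(H,n)$,
$$s\doteq\Theta_{H(\fq)}\prod_{\psi\notin\Lambda}e_\psi^{-m_\psi}.$$
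If $\Theta_K\neq0$ then it has degree $\dim V^K$.
\end{lemma}

\begin{proof}
Multiplication by $p$ maps a non-zero class $\fc$ onto a class $p\fc$, with fibres of constant size $\mu_\fc$. We have $\mu_\fc=1$ if $\chi_\fc$ has infinite order, $\mu_\fc=p-1$ if it has order $p$, and $\mu_\fc=p$ otherwise. In each case the definition of the order gives
\begin{equation}\label{eq:rec}
\ell_\fc=p^n\mu_\fc\,\ell_{p\fc}-\sum_{\psi\in\fc}m_\psi .
\end{equation}

Let $\lambda(\chi_\fc)=\ell_\fc$, and let $\lambda$ vanish on all other characters. Put $m'_\psi=p^n\lambda(p\psi)-\lambda(\psi)$ for $\psi\neq0$. By Lemma \ref{lem:b},
$$\prod_\chi b_\chi^{\lambda(\chi)}\doteq\Theta_{H(\fq)}\prod_{\psi\neq0}\hat e_\psi^{\,-m'_\psi}.$$
By (\ref{eq:rec}), the functions $m'$ and $m$ have the same sum over each non-zero class.

For $\psi=u\chi_\fc$, let $w_\psi$ be the value of $[u](T)/T$ at $e_{\chi_\fc}$. This is a unit of degree $0$ in $\cO$. It reduces to $u$ when $e_{\chi_\fc}\in\fq$, so $\hat e_\psi\doteq w_\psi\hat e_{\chi_\fc}$ at every $\fq\in Z(H,n)$. Hence
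$$s=\prod_{\psi\neq0}w_\psi^{\,m'_\psi-m_\psi}\prod_\chi b_\chi^{\lambda(\chi)}$$
has the required values.

Whenever $\theta_\chi\neq0$, the two sides of the formula in Lemma \ref{lem:b} have the same degree. Counting degrees with $\Lambda=0$ gives the degree of $s$, and counting with $\Lambda=(H/K)^\vee$ then gives that of $\Theta_K$.
\end{proof}

If $H\notin U$ and $n=c(H)<\infty$, we put $s=0$ and $\Theta_K=0$ for all $K$.

\begin{lemma}\label{lem:agree}
In either case, $\Theta_K\equiv x_K$ modulo $I_{n+d(H/K)}$ for every $p$-toral $K\subseteq H$.
\end{lemma}

\begin{proof}
Put $d=d(H/K)$. We first show that $(K,n+d)$ is live if and only if $\Theta_K\neq0$. The group $H/K$ is a product of $d$ cyclic $p$-groups and some circles. There is therefore a chain of $p$-toral subgroups $H=K_0\supset\cdots\supset K_t=K$ giving steps $(K_i,n_i)\step(K_{i+1},n_{i+1})$, where $n_i=n+d(H/K_i)$. If $H\notin U$, none of these points is live, by Definition \ref{defn:adm}(3).

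If $H\in U$ we argue by induction along the chain. Apply Lemma \ref{lem:s} to the group $H/K_{i+1}$ and the representation $V^{K_{i+1}}$. This leaves $\Theta_{K_i}$ and $\Theta_{K_{i+1}}$ unchanged. Restrict the resulting element $s$ to $C=K_i/K_{i+1}$, and map it to the ring $\cV$ of Lemma \ref{lem:dvr}. Both primes of $\cV$ pull back into $Z(H/K_{i+1},n)$, with subgroups $C$ and $1$ and heights exactly $n_i$ and $n_{i+1}$.

At the generic prime, Lemma \ref{lem:s} shows that the image of $s$ is zero if $\Theta_{K_i}=0$, and otherwise has valuation equal to the order $\ell$ of the step. At the closed prime it shows that the image is a unit if and only if $\Theta_{K_{i+1}}\neq0$. Thus $\Theta_{K_{i+1}}\neq0$ if and only if $\Theta_{K_i}\neq0$ and $\ell=0$. Live points obey the same rule, which completes the induction.

If $(K,n+d)$ is live, then $\Theta_K$ and $x_K$ are powers of $v_{n+d}$ of the same degree, so they are equal. If it is not, then $\Theta_K=0$ and $x_K\in I_{n+d}$.
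\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Proposition \ref{prop:ab}]
Write $V=\sum m_\chi\chi$ over $A$. Let $Z$ be the set of primes $\fq$ with $c(H(\fq))<\infty$ and $I_{c(H(\fq))}\subseteq\fq$. For $\fq\in Z$, put
$$\sigma(\fq)=x_{H(\fq)}\prod_{e_\chi\notin\fq}e_\chi^{-m_\chi}\in\kappa(\fq).$$

A subgroup $K$ close enough to $H$ lies in $H$, meets all its components, and has $c(K)=c(H)$. Then $H/K$ is a torus, and $H$ is $p$-toral if $K$ is. By compactness of $\sub(A)$, finitely many sets $Z(H,c(H))$ cover $Z$. Each lies in $Z$, since the target of a step is a point. By Lemma \ref{lem:b} each is the zero set of a homogeneous ideal containing $p$. By Lemmas \ref{lem:s} and \ref{lem:agree}, the function $\sigma^{p-1}$ is represented on each by a homogeneous element of $\cO$.

Suppose $s'$ and $s''$ represent the same power of $\sigma$ on the zero sets of two such ideals $I'$ and $I''$. Then $s'-s''$ lies in the radical of $I'+I''$. For some power $q$ of $p$ we therefore have
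$$(s')^q-(s'')^q=a'+a''$$
with homogeneous $a'\in I'$ and $a''\in I''$. The element $(s')^q-a'$ represents a power of $\sigma$ on the union. By induction there is a homogeneous $s\in\cO$ representing some $\sigma^j$ on all of $Z$.

Let $y=s\prod u_\chi^{jm_\chi}\in\pi^A_{jV}b_A$. Fix $L$ with $c(L)<\infty$, and consider
$$z=h(\Phi^Ly)-x_L^j$$
in the commutative ring $MU_{2*}\Phi^Lb_A$. The two formal group laws over this ring are strictly isomorphic. They therefore define the same ideal $I_{c(L)}$, and the same element $x_L$ modulo that ideal. A prime containing $I_{c(L)}$ pulls back to a prime $\fq\in Z$ with $H(\fq)=L$, so it contains $z$ by (\ref{eq:loc}). Hence $z$ is nilpotent modulo $I_{c(L)}$.

By Lemma \ref{lem:dict}, $z$ becomes nilpotent in $MU_*\Phi^L(b_A\sm\End(X))$. If $c(L)=\infty$ this ring is zero. The image of $y$ is thus a realization.
\end{proof}

\section{The classification of periodic maps}
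We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose there is a map with locus $U$. Definition \ref{defn:adm}(1) holds by Corollary \ref{cor:lc} and the definition of a periodic map. By Lemma \ref{lem:dict} an iterate realizes the pattern (\ref{eq:x}), so $(V,U)$ is admissible by Proposition \ref{prop:nec}.

Conversely, suppose $(V,U)$ is admissible. Then so are the induced data on all subquotients. Propositions \ref{prop:ab}, \ref{prop:flag} and \ref{prop:borel} show that $MU\sm\End(X)$ realizes $x$. By Theorem \ref{thm:descent} so does $\End(X)$, and a realization has locus $U$ by Lemma \ref{lem:dict}.

The last two assertions follow from Lemmas \ref{lem:dict} and \ref{lem:unique}, applied to $\End(X)$ and to $\End(X\vee X')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exist}]
Put $n=c(H)$ and $N=N_G(H)$. Choose a complex representation $\widetilde W$ of $G$ so large that the representation $W=\widetilde W/\widetilde W^H$ of $N$ satisfies Lemma \ref{lem:near} for the function $c$ and the manifold $G/H$. Let $U$ consist of the conjugates of the subgroups $K\subseteq H$ with $W^K=0$. This set is compact, and it is open by the Montgomery--Zippin theorem. By (\ref{eq:fusion}), a subgroup $K\subseteq H$ lies in $U$ only if $W^K=0$.

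Let $V=\C^{a+1}-\widetilde W$, where $a=\dim_\C\widetilde W^H$. For $K\in U$ we have $\dim V^K=2$ and $c(K)=n$, so the live points are the $(K,n)$ with $K\in U$.

A cyclic step from a live point has positive order, and its target is not live. Consider a circle step $(K,n)\step(K',n)$ from a live point, with $K\subseteq H$. It has $\ell\geq0$, with equality exactly when $W^{K'}=0$, that is, when its target is live.

It remains to show that a step $(L,m)\step(K,n)$ with live target has live source. We may assume $K\subseteq H$. Since $L$ normalizes $K$, (\ref{eq:fusion}) gives $L\subseteq N$. Since $W^L=0$, we have $c(LH)=c(L)\leq m$. The group $LH/H$ is a quotient of $L/K$, so if it were non-trivial there would be a step $(LH,m)\step(H,n)$. Hence $L\subseteq H$, so $L\in U$ and $m=n$. Thus $(V,U)$ is admissible.

For the last assertion, take $H$ of maximal dimension among the subgroups at which $c$ is least.
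\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:central}]
If $f$ has a locus, then an iterate realizes the associated pattern. Its two images in $\End(X)\sm\End(X)$ have equal powers by Lemma \ref{lem:unique}.

Conversely, put $R=\End(\Phi^HX)$ and $g=\Phi^Hf^j$, and suppose $g\sm1=1\sm g$ in $\pi_*(R\sm R)$. Then $g\sm 1$ commutes with every element $z\sm1$. Since $R\to R\sm R$ is split injective, $g$ is central in $\pi_*R$. By (N3), either $g$ is nilpotent, or a power of $g$ differs from the identity or a $v_{c(H)}$-self map by a central nilpotent. In the second case $\Phi^Hf$ is periodic.
\end{proof}

\section{The circle group}
We end with two examples showing the effect of circle steps. Let $G=\T$, let $z$ be the standard character, and let $X$ be a finite spectrum of type $n\geq1$ with trivial action.

\begin{example}
Take $V=p^nz-z^p$, and let $U$ consist of all subgroups except $C_p$. The live points are $(1,n)$ and the $(H,m)$ with $H\neq1,C_p$ and $m\geq n$.

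Steps between subgroups other than $1$ and $C_p$ have order $0$, and steps into $C_p$ have positive order. The step $(\T,m)\step(1,m)$ has order $p^m-p^n$. For $a\geq2$, the step $(C_{p^a},m)\step(1,m+1)$ has order $p^{m+1}-p^n>0$. A step from $C_p$ has neither end live. Thus $(V,U)$ is admissible, and for some $j\geq1$ there is a $\T$-map
$$S^{jp^nz}\sm X\lra S^{jz^p}\sm X$$
which is an equivalence on geometric $\T$-fixed points and whose underlying map is a $v_n$-self map.
\end{example}

\begin{example}\label{ex:no}
Take $V=z+\C^{p^n-1}$, and let $U$ consist of the non-trivial subgroups. The live points are the $(H,n)$ with $H\neq1$. Every cyclic step from a live point has order at least $(p-1)p^n-1>0$, and no cyclic step has live target. A self-map with the prescribed locus therefore exists over every finite subgroup of $\T$. However, the step $(\T,n)\step(1,n)$ has order $-1$, so there is no such $\T$-map in any degree $jV$.
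\end{example}

\begin{thebibliography}{BHLM}
\bibitem[BS]{BS} P.~Balmer and B.~Sanders, {\em The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017), 283--326.
\bibitem[BGH]{BGH} T.~Barthel, J.P.C.~Greenlees and M.~Hausmann, {\em On the Balmer spectrum for compact Lie groups}, Compos. Math. 156 (2020), 39--76.
\bibitem[BHN+]{BHN} T.~Barthel, M.~Hausmann, N.~Naumann, T.~Nikolaus, J.~Noel and N.~Stapleton, {\em The Balmer spectrum of the equivariant homotopy category of a finite abelian group}, Invent. Math. 216 (2019), 215--240.
\bibitem[BC]{BC} M.~Behrens and J.~Carlisle, {\em Periodic phenomena in equivariant stable homotopy theory}, 2025.
\bibitem[BHLM]{BHLM} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier, {\em Periodicity in $G$-spectra}, arXiv:2612.04707.
\bibitem[DHS]{DHS} E.S.~Devinatz, M.J.~Hopkins and J.H.~Smith, {\em Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.
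\bibitem[G]{G} J.P.C.~Greenlees, {\em The Balmer spectrum of rational equivariant cohomology theories}, J. Pure Appl. Algebra 223 (2019), 2845--2871.
\bibitem[HM]{HM} M.~Hausmann and L.~Meier, {\em Invariant prime ideals in equivariant Lazard rings}, 2025.
\bibitem[HS]{HS} M.J.~Hopkins and J.H.~Smith, {\em Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.
\bibitem[I]{Illman} S.~Illman, {\em The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983), 487--501.
\bibitem[LMS]{LMS} L.G.~Lewis, J.P.~May and M.~Steinberger, {\em Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.
\bibitem[MNN]{MNN} A.~Mathew, N.~Naumann and J.~Noel, {\em Derived induction and restriction theory}, Geom. Topol. 23 (2019), 541--636.
\bibitem[MZ]{MZ} D.~Montgomery and L.~Zippin, {\em A theorem on Lie groups}, Bull. Amer. Math. Soc. 48 (1942), 448--452.
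\end{thebibliography}
\end{document}
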